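\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{claim}[thm]{Claim}
\numberwithin{equation}{section}
\newcommand{\bP}{{\mathbf P}}
\newcommand{\bF}{{\mathbb F}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sI}{{\mathcal I}}
\newcommand{\sJ}{{\mathcal J}}
\newcommand{\sL}{{\mathcal L}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sR}{{\mathcal R}}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\codim}{codim}

\begin{document}

\title[Curves on very general hypersurfaces]{Genus of curves on very general
hypersurfaces in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
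\maketitle

\section{Introduction}

Fix an algebraically closed field $k$ of characteristic $p>0$ and an integer
$n\geq 3$. Let
\begin{equation}\label{X}
X=\{F=0\}\subset \bP^n_k
\end{equation}
be a very general hypersurface of degree $d$, by which we mean that the
coefficients of $F$ are algebraically independent over the prime field. A
curve is understood to be reduced and irreducible, and its genus is the genus
of its normalization.

Over the complex numbers, Clemens [C] showed that a very general hypersurface
of degree $d\geq 2n-1$ contains no rational curve. Voisin [V] lowered the bound
to $d\geq 2n-2$, for $n\geq 4$. This is optimal, since every hypersurface of
smaller degree contains a line. For $n=3$ and $d\geq 5$, Xu [X] proved that the
least genus of a curve on the surface is $d(d-3)/2-2$. This settled the
conjecture of Harris that such a surface carries neither rational nor elliptic
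curves.

In characteristic $p$, smooth hypersurfaces of arbitrarily large degree can be
unirational [SK]. Nevertheless Riedl and Woolf [RW] obtained the analogue of
the result of Clemens:

\begin{thm}[Riedl--Woolf]\label{RW}
If $d\geq 2n-1$, then the hypersurface $X$ of (\ref{X}) contains no rational
curve.
\end{thm}

This stops one degree short of the optimal bound, and they point out that they
know no proof of Voisin's theorem in positive characteristic. Their result also
says nothing about curves of positive genus, for instance about elliptic curves
on the quintic surface. One is therefore led to ask:

\vspace{5pt}

{\it Do the theorems of Voisin and of Xu hold in every characteristic?}

\vspace{5pt}

The complex proofs use the fact that the normalization of a curve on $X$
follows every first order deformation of $X$. In characteristic $p$ the smooth
model of the curve may exist only over an inseparable extension of the field of
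coefficients, and then it need not follow these deformations. Voisin's proof
moreover integrates a distribution, which has no direct counterpart in
characteristic $p$.

We answer the question affirmatively, with no restriction on $p$.

\begin{thm}\label{main}
Let $X$ be as in (\ref{X}), with $d\geq\max\{5,\,2n-2\}$, and let $C\subset X$
be a curve of genus $g$.
\begin{enumerate}
\item If $C$ lies in a plane, then $\deg C=d$ and
$$g\geq \binom{d-1}{2}-3(n-2).$$
\item If $C$ does not lie in a plane, then
$$g\geq (d-n)^2-n+2.$$
\end{enumerate}
In particular $X$ contains no rational curve and no elliptic curve.
\end{thm}

Let $h_C(j)$ denote the number of conditions which $C$ imposes on forms of
degree $j$. In the range of Theorem~\ref{RW}, the proof gives the following
finer estimate.

\begin{proposition}\label{hilb}
Let $X$ be as in (\ref{X}), with $d\geq 2n-1$. Then every curve $C\subset X$
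has genus
$$g\geq h_C(d-n-1)-n+2.$$
\end{proposition}

For surfaces we deduce Xu's sharp bound, together with a boundedness statement.

\begin{cor}\label{surf}
Let $X\subset\bP^3_k$ be a very general surface of degree $d\geq 5$.
\begin{enumerate}
\item The least genus of a curve on $X$ is $d(d-3)/2-2$. For $d\geq 6$ it is
attained only by plane sections.
\item Every curve on $X$ of genus at most $\binom{d-1}{3}-2$ has degree at most
$d(d-4)$.
\end{enumerate}
\end{cor}

The idea is to vary $F$ by multiples of $x_0\cdots x_n$. The curve then moves
with at least $h_C(d-n-1)$ parameters, while it meets the coordinate
hyperplanes inside a fixed set of dimension $n-2$. If such a family covers
$\bP^n$, it has at most $g+n-2$ parameters (Lemma~\ref{key}). We prove this with
Milnor symbols in place of differential forms, so that inseparability does no
harm. The family can fail to cover $\bP^n$ only if $d=2n-2$, and we treat that
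case by extracting $p$-th roots (Lemma~\ref{contact}).

Two other results in characteristic $p$ are close to ours. (1) Smith [S] proved
that the covering gonality of a very general hypersurface of degree $d\geq n+1$
is at least $(d-n+2)/2$. This concerns only curves which sweep out $X$.
(2) Tyomkin [T] proved, by tropical methods, that plane curves of degree $e$
and genus $g$ move with at most $3e+g-1$ parameters. The case $r=2$ of
Lemma~\ref{key} is a form of his bound. Over the complex numbers, the absence
of elliptic curves on the very general sextic threefold is due to Clemens and
Ran [CR].

\begin{remark}
Our bounds do not tend to infinity with $\deg C$. In particular we do not prove
the characteristic $p$ analogue of the inequality
$2g-2\geq (d-2n+1)\deg C$ of [C].
\end{remark}

\section{Plane curves on $X$}

From now on $d\geq\max\{5,\,2n-2\}$. We begin with part (1) of
Theorem~\ref{main}.

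\begin{proposition}\label{plane}
Every plane section of $X$ is reduced and irreducible, of genus at least
$\binom{d-1}{2}-3(n-2)$.
\end{proposition}

We count parameters by transcendence degrees. Let $\bF\subset k$ be the
algebraic closure of the prime field. Enlarging $k$ changes neither the genus
nor the Hilbert function of a curve, so we assume that $k$ has infinite
transcendence degree over $\bF$. The letter $K$ denotes an algebraically closed
subfield of $k$, of finite transcendence degree. If $Z$ is a finite collection
of points, forms or subvarieties, then $K\gen{Z}$ is the smallest algebraically
closed subfield which contains $K$ and over which they are defined. We write
$\td(Z/K)$ for its transcendence degree over $K$. A $k$-point of an irreducible
$K$-variety is {\it generic over $K$} if it lies in no proper closed subset
defined over $K$. The word {\it general} refers to a dense open subset. Finally
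$S_j$ is the space of forms of degree $j$, and $I_Z(j)\subset S_j$ consists of
those vanishing on $Z$.

\begin{remark}\label{count}
Suppose $F=F_0+Qw$, where $F_0$ and $Q$ are forms defined over $K$ and
$w\in S_j$ is generic over $K$. Let $C\subset X$ be a curve on which $Q$ does
not vanish identically. The forms $w'$ with $F_0+Qw'\in I_C(d)$ make up a coset
of $I_C(j)$, defined over $K\gen{C}$. Hence
$\dim S_j\leq\td(C/K)+\dim I_C(j)$, that is,
$$\td(C/K)\geq h_C(j).$$
Taking $F_0=0$ and $Q=1$, we get $\td(C/\bF)\geq h_C(d)$.
\end{remark}

The opposite estimate comes from the next lemma, for which we need two known
results.

\vspace{5pt}

\noindent{\bf Reciprocity law} [GS, Section 7.4]. {\it Let $\widetilde C$ be a
smooth projective curve over $k$. For a point $z\in\widetilde C$, let
$\partial_z\colon K^M_{r+1}(k(\widetilde C))\to K^M_r(k)$ be the tame symbol on
Milnor $K$-groups, so that
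$$\partial_z\{\psi,w_1,\ldots,w_r\}=\ord_z(\psi)\,\{w_1(z),\ldots,w_r(z)\}$$
if the $w_j$ are units at $z$. Then $\sum_z\partial_z=0$.}

\vspace{5pt}

\noindent{\bf Rado's theorem} [Ra]. {\it Let $A_1,\ldots,A_s$ be finite subsets
of $k$. Suppose that $\bigcup_{i\in I}A_i$ has transcendence degree at least
$|I|$ over a given subfield, for every set of indices $I$. Then there are
elements $a_i\in A_i$ such that $a_1,\ldots,a_s$ are algebraically independent
over that subfield.}

\vspace{5pt}

In the proof below, the symbol of the affine coordinates plays the role which a
holomorphic form has in the work of Mumford [M] and Roitman [Ro] on zero-cycles.
Moving a general point into a divisor by rational equivalence, in order to
reach a contradiction, is also the strategy of [RW] and [S].

\begin{lemma}\label{key}
Let $r\geq 2$ and let $C\subset\bP^r_k$ be a curve of genus $g$. Assume that
\begin{enumerate}
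\item[(a)] a point of $C$ which is generic over $K\gen{C}$ is a generic point
of $\bP^r$ over $K$;
\item[(b)] no point of $C$ lies on two coordinate hyperplanes, and
$\td(z/K)\leq r-2$ for each point $z\in C$ which lies on one of them.
\end{enumerate}
Then $\td(C/K)\leq g+r-2$.
\end{lemma}

\begin{proof}
Suppose that $\td(C/K)\geq g+r-1$. Put $K_1=K\gen{C}$ and $e=\deg C$, and let
$\widetilde C$ be the normalization. The finitely many points of $\widetilde C$
lying over the coordinate hyperplanes will be called boundary points. Choose a
form $A$, with coefficients in $K$, which vanishes at no boundary point. It cuts
out a divisor $Z$ on $\widetilde C$, and we may arrange that
$N=\deg Z>3g+e^2$. Let $y_1+\cdots+y_N$ be a member of the complete linear system
$|Z|$ which is generic over $K_1$. Then $\td(y_1,\ldots,y_N/K_1)=N-g$. We write
$y_I$ both for the collection $(y_i)_{i\in I}$ and for its sum.

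\begin{claim}\label{hall}
Any $N-g$ of the $y_i$ are independent generic points of $\widetilde C$ over
$K_1$. Identifying them with their images in $\bP^r$, we have
$$\td(y_I/K)\geq |I|+r-1\qquad\text{for every nonempty } I.$$
\end{claim}

\noindent{\it Proof}: Let $|I|=N-g$ and let $J$ be the complement of $I$. The
divisor $y_I$ belongs to $|Z-y_J|$, which has dimension $N-2g$ by Riemann--Roch.
Therefore $\td(y_J/K_1)=g$. So $y_J$ is a generic effective divisor of degree
$g$, and hence it is the only member of $|Z-y_I|$. It is thus defined over
$K_1\gen{y_I}$, which gives $\td(y_I/K_1)=N-g$. This is the first assertion.

If $1\leq |I|\leq N-g$, then one point of $y_I$ contributes $r$ to
$\td(y_I/K)$, by (a), and each further point contributes at least $1$. If
$|I|\geq N-g$, then $y_I$ contains more than $e^2$ distinct points of $C$. By
B\'ezout's theorem, the forms of degree $e$ vanishing on $y_I$ are exactly those
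vanishing on $C$, and these cut out $C$ as a set. Hence
$K_1\subset K\gen{y_I}$, and
$$\td(y_I/K)=\td(C/K)+N-g\geq N+r-1.$$
The claim follows.

\vspace{5pt}

Let $u_j=x_j/x_0$, for $1\leq j\leq r$. By the claim,
$\td(y_I/K\gen{y_1})\geq |I|$ for every $I\subset\{2,\ldots,N\}$. Rado's theorem
now provides, for each $i\geq 2$, an element
$a_i\in\{u_1(y_i),\ldots,u_r(y_i)\}$ such that
$$u_1(y_1),\ldots,u_r(y_1),\ a_2,\ldots,a_N$$
are algebraically independent over $K$. Complete this list to a transcendence
basis of $k$ over $K$. Let $K'$ be the field generated over $K$ by the members of
the basis other than the $u_j(y_1)$. On $K'(u_1(y_1),\ldots,u_r(y_1))$ take the
monomial valuation which is trivial on $K'$ and sends $u_j(y_1)$ to the $j$-th
standard basis vector of the lexicographically ordered group ${\mathbb Z}^r$. As
$k$ is algebraic over this field, it extends to a valuation
$v\colon k^*\to\bQ^r$. In a polynomial relation over $K$, two distinct monomials
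must have the same value. Consequently
\begin{equation}\label{dep}
\begin{array}{c}
\text{elements of $k^*$ which are algebraically dependent over $K$}\\
\text{have linearly dependent values.}
\end{array}
\end{equation}

Define a homomorphism $\delta\colon K^M_r(k)\to\bQ$ by
$$\delta\{b_1,\ldots,b_r\}=\det\big(v(b_1),\ldots,v(b_r)\big).$$
It is well defined, since $b+b'=1$ forces $v(b)=0$, or $v(b')=0$, or
$v(b)=v(b')$. Let $\psi$ be a rational function on $\widetilde C$ with divisor
$y_1+\cdots+y_N-Z$, and put
$$\delta_z=\delta\,\partial_z\{\psi,u_1,\ldots,u_r\}.$$

If $z$ is not a boundary point, then
$\delta_z=\ord_z(\psi)\,\delta\{u_1(z),\ldots,u_r(z)\}$. This equals $1$ for
$z=y_1$. It vanishes for $z=y_i$ with $i\geq 2$, because $v(a_i)=0$. It vanishes
for $z$ in $Z$ by (\ref{dep}), because $A(z)=0$. At the remaining such points
$\ord_z(\psi)=0$.

Now let $z$ be a boundary point, lying over $\{x_i=0\}$, and choose $j\neq i$.
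Put $w_1=x_i/x_j$, and let $w_2,\ldots,w_r$ be the functions $x_l/x_j$ with
$l\neq i,j$. The $w$'s and the $u$'s are two bases of the group of Laurent
monomials of degree zero, and $\delta\partial_z$ is alternating. Since
$\psi,w_2,\ldots,w_r$ are units at $z$, we obtain
$$\delta_z=\pm\ord_z(w_1)\,\delta\{\psi(z),w_2(z),\ldots,w_r(z)\}.$$
By (b), the $r-1$ elements $w_2(z),\ldots,w_r(z)$ are algebraically dependent
over $K$. So $\delta_z=0$ by (\ref{dep}).

Altogether $\sum_z\delta_z=1$, which contradicts the reciprocity law.
\end{proof}

The following count extends the one made in [CR] for the complex sextic
threefold.

\vspace{5pt}

\noindent{\it Proof of Proposition~\ref{plane}}:\quad A line $\ell$ has
$\td(\ell/\bF)\leq 2n-2<d+1=h_\ell(d)$. By Remark~\ref{count}, $X$ contains no
line, and hence no plane. Let $C\subset X$ be a curve of degree $e$ and genus
$g$, lying in a plane $\Lambda$. Then $e\leq d$ and $e\neq 1,\,d-1$.

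Choose coordinates $x_0,x_1,x_2$ on $\Lambda$, defined over $\bF\gen{\Lambda}$,
such that $C$ avoids the three coordinate points. Normalize the equation of $C$
so that $x_0^e$ has coefficient $1$. There are $3e-1$ other monomials of degree
$e$ which are not divisible by $x_0x_1x_2$. Let $K$ be the algebraic closure of
the field generated by their coefficients over $\bF\gen{\Lambda}$. Then
condition (b) of Lemma~\ref{key} holds, with $r=2$. If condition (a) fails, then
$C$ is defined over $K$. In either case $\td(C/K)\leq g$, and Remark~\ref{count}
gives
\begin{equation}\label{pl}
ed+1-\binom{e-1}{2}=h_C(d)\leq \td(C/\bF)\leq 3(n-2)+3e-1+g.
\end{equation}
As $g\leq\binom{e-1}{2}$, this implies $e(d-e)\leq 3(n-2)$. But for
$2\leq e\leq d-2$ we have $e(d-e)\geq 2(d-2)\geq 4(n-2)$. Therefore $e=d$, and
(\ref{pl}) is the asserted inequality. $\Box$

\section{The non-planar case}

Put $m=d-n-1$, so that $m\geq\max\{1,\,n-3\}$. Let $G=GL_{n+1}$. Fix a point
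$x\in\bP^n(\bF)$, with stabilizer $P\subset G$, and set
$$M_j=I_x(j),\qquad V=M_d.$$
These spaces and their subvarieties are regarded as varieties over $\bF$.

For the whole section we fix a curve $C\subset X$ of genus $g$, and a point
$y\in C$ which is generic over $\bF\gen{F,C}$. Only the last lemma requires $C$
to be non-planar. We replace $(F,C,y)$ by its transform under an element of
$G(k)$ which is generic over $\bF\gen{F,C,y}$. This preserves our hypotheses.
Let
$$\sR\subset S_d\times\bP^n$$
be the smallest closed subvariety, defined over $\bF$, which contains $(F,y)$.
It is irreducible and $G$-stable, and
\begin{equation}\label{dimR}
\dim\sR=\td(F,y/\bF)\geq\dim S_d+1.
\end{equation}
Let $R\subset V$ be the fibre of $\sR$ over $x$. The orbit map $G\to\bP^n$ has
Zariski local sections, so $\sR\to\bP^n$ is locally trivial. Hence $R$ is
irreducible and $P$-stable, and
\begin{equation}\label{codimR}
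\codim_V R\leq n-2.
\end{equation}

For a tuple $L=(L_1,\ldots,L_d)$ of linear forms, consider the chain of
subspaces
$$0=U_0\subset U_1\subset\cdots\subset U_d=V,\qquad
U_j=L_{j+1}\cdots L_d\cdot M_j.$$
If $Y\subset V$ is irreducible and closed, let $c_j(Y)$ be the codimension in
$V$ of the closure of $Y+U_j$, for general $L$. Thus $c_0(Y)=\codim_VY$.

The first lemma is a nonlinear variant of the growth argument of [CR, Section
3]. Similar dimension counts on Grassmannians appear in [RW] and [CoR].

\begin{lemma}\label{drop}
If $c_j(Y)>0$, then $c_{j+1}(Y)<c_j(Y)$.
\end{lemma}

\begin{proof}
Suppose $c_{j+1}(Y)=c_j(Y)$. Choose a dense open set $\Omega\subset (S_1)^d$,
stable under permutations, on which both codimensions take their general value.
For $L\in\Omega$, irreducibility gives
$$\overline{Y+U_j}=\overline{Y+U_{j+1}}.$$
Call this variety $Y(L)$. The left side is symmetric in $L_{j+1},\ldots,L_d$,
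and the right side does not involve $L_1,\ldots,L_{j+1}$. So $Y(L)=Y(L')$
whenever $L,L'\in\Omega$ differ in a single entry. A given $L\in\Omega$ can be
changed into a general $L'$ one entry at a time, without leaving $\Omega$.
Therefore $Y(L)$ is stable under translation by
$L'_{j+2}\cdots L'_d\cdot M_{j+1}$, for all general $L'$. These subspaces span
$V$, and so $c_j(Y)=0$.
\end{proof}

\begin{lemma}\label{cover}
If $c_m(R)=0$, then $g\geq h_C(m)-n+2$.
\end{lemma}

\begin{proof}
Let $\sL$ be the variety of coordinate systems $\xi=(x_0,\ldots,x_n)$ on
$\bP^n$, and write $Q=x_0\cdots x_n$. Choose $\xi\in\sL(k)$ generic over
$\bF\gen{F,C,y}$. In these coordinates write $F=F_0+Qw$, where no monomial of
$F_0$ is divisible by $Q$, and put $K=\bF\gen{\xi,F_0}$. Then $w\in S_m$ is
generic over $K$, so $\td(C/K)\geq h_C(m)$ by Remark~\ref{count}. It remains to
check the hypotheses of Lemma~\ref{key}, with $r=n$.

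By the choice of $\xi$, no point of $C$ lies on two coordinate hyperplanes. The
points of $C\cap\{x_i=0\}$ lie on $\{x_i=F_0=0\}$, which has dimension $n-2$ and
is defined over $K$. This gives (b).

Let $\sE\to\sL$ be the vector bundle with fibres $S_d/QS_m$. Reduction modulo
$Q$ defines a $G$-equivariant morphism
$$\sR\times\sL\longrightarrow\bP^n\times\sE.$$
When $Q(x)\neq 0$, the map $V\to S_d/QS_m$ is surjective with kernel $QM_m$.
As $d-m=n+1$, the hypothesis $c_m(R)=0$ says that our morphism is dominant on
the fibres over $x$. By equivariance it is dominant. Now $(F,y,\xi)$ is generic
in $\sR\times\sL$ over $\bF$, so its image is generic in $\bP^n\times\sE$. In
particular $y$ is a generic point of $\bP^n$ over $K$. Since $y$ is generic on
$C$ over $K\gen{C}$, this gives (a).
\end{proof}

The next three lemmas serve for the case $c_m(R)>0$. The distinguished line
which appears here was found by Voisin [V]; compare [CR, Lemma 3.2]. Note that
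\begin{equation}\label{two}
I_\ell(d)+I_{\ell'}(d)=V\qquad\text{for distinct lines $\ell,\ell'$ through $x$.}
\end{equation}

\begin{lemma}\label{linear}
Let $T\subset V$ be a linear subspace of codimension $c\geq 2$, with
$c_1(T)=c-1$. Then $T\supset I_\ell(d)$ for a unique line $\ell$ through $x$.
\end{lemma}

\begin{proof}
For $Q=L_2\cdots L_d$, let $\mu_Q\colon M_1\to V/T$ be multiplication by $Q$. It
has rank one for general $Q$, and hence rank at most one for all $Q$. Fix
general $L_3,\ldots,L_d$ and let $L_2$ vary. We get a vector space of maps of
rank at most one. In such a space the nonzero members have a common image or a
common kernel. Here the images span $(T+U_2)/T$, which has dimension at least
two by Lemma~\ref{drop}. So the kernel does not depend on $L_2$.

The same holds for each factor of $Q$. Changing one factor at a time, we see
that $\ker\mu_Q$ is a fixed hyperplane of $M_1$, for general $Q$. It equals
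$I_\ell(1)$ for some line $\ell$ through $x$. The general products $Q$ span
$S_{d-1}$, so $I_\ell(d)\subset T$. Uniqueness follows from (\ref{two}).
\end{proof}

Over the complex numbers, the conclusion of the following lemma is reached by
integrating a distribution; see [V] and [CR, Section 6]. That step is replaced
here by Claim~\ref{const}.

\begin{lemma}\label{contact}
Let $Y\subset V$ be irreducible, closed and $P$-stable, of codimension
$c=d-n\geq 2$. Suppose $c_1(Y)=c-1$. Then for every $f\in Y$ there is a line
$\ell$ through $x$ such that $f|_\ell$ vanishes at $x$ to order at least $d$.
\end{lemma}

\begin{proof}
In this proof $Q$ denotes a product of $d-1$ nonzero linear forms, and
$\pi_Q\colon Y\to V/QM_1$ is the projection. Let $Y^\circ$ be the smooth locus of
$Y$, and let $T_f\subset V$ be the tangent space at $f\in Y^\circ$.

For general $Q$ the image of $\pi_Q$ has codimension $c-1$. So the image of the
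differential of $\pi_Q$ has codimension at least $c-1$ at every point of
$Y^\circ$. Together with Lemma~\ref{drop}, this gives $c_1(T_f)=c-1$ for all
$f\in Y^\circ$. By Lemma~\ref{linear} there is a unique line $\lambda(f)$ through
$x$ with $I_{\lambda(f)}(d)\subset T_f$. The space $I_{\lambda(f)}(1)$ is the
kernel of the map $M_1\to{\rm Hom}(S_{d-1},V/T_f)$, which has constant rank. Thus
$\lambda$ is a $P$-equivariant morphism from $Y^\circ$ to the space $\bP^{n-1}$ of
lines through $x$.

Fix such a line $\ell$ and put $W=\lambda^{-1}(\ell)$. The orbit map
$P\to\bP^{n-1}$ is surjective and has Zariski local sections. Hence $W$ is smooth
and irreducible, of codimension $c+n-1=d-1$ in $V$. It is preserved by the
stabilizer $P_\ell$ of $\ell$, which contains the scalars.

\begin{claim}\label{fibre}
For a dense set of pairs $(f,Q)$ with $f\in W$, there is a smooth locally closed
subvariety $B\subset W\cap(f+QM_1)$ through $f$, whose tangent space at $f$ is
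$Q\cdot I_\ell(1)$.
\end{claim}

\noindent{\it Proof}: Let $Q$ be general, and let $Y'$ be the smooth locus of
the closure of $\pi_Q(Y)$. Since $c_1(T_f)=c_1(Y)$, the generic rank of $d\pi_Q$
is $\dim Y'$. So $\pi_Q$ restricts to a smooth morphism $Y_Q\to Y'$ on a dense
open set $Y_Q\subset Y^\circ$. Let $B$ be its fibre through a point $f$. It is
smooth, with tangent space $T_f\cap QM_1$. This is a hyperplane of $QM_1$
containing $Q\cdot I_{\lambda(f)}(1)$, so the two are equal. For $f'\in B$, the
space $T_{f'}+QM_1$ is the preimage of the tangent space of $Y'$ at $\pi_Q(f)$.
It is therefore independent of $f'$, and it is a proper subspace of $V$, as
$c\geq 2$. By (\ref{two}), $\lambda$ is constant on $B$.

Thus the pairs $(f,Q)$ with $f\in Y^\circ$ which have the required property,
with $\lambda(f)$ in place of $\ell$, form a dense set. This set is $P$-stable,
and $P$ is transitive on the lines through $x$. So the set is dense in the fibre
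over $\ell$, as claimed.

\vspace{5pt}

It follows that $Q\cdot I_\ell(1)\subset T_fW$ for all $f\in W$ and all $Q$,
because this condition is closed. Hence $I_\ell(d)\subset T_fW$. Write $\bar h$
for the restriction of a form $h$ to $\ell$, and put $\overline V=V/I_\ell(d)$,
a space of dimension $d$. As $W$ is a cone of codimension $d-1$, a general
$f\in W$ satisfies $\bar f\neq 0$ and
\begin{equation}\label{tangent}
T_fW=I_\ell(d)\oplus\bF f.
\end{equation}

\begin{claim}\label{const}
The rational map $\phi\colon W\dashrightarrow\bP(\overline V)$ given by
$\phi(f)=[\bar f]$ is constant.
\end{claim}

\noindent{\it Proof}: Suppose it is not, and fix a basis of $\overline V$. Let
$q$ be the largest power of $p$ such that all the affine coordinates of $\phi$
are $q$-th powers in the function field of $W$. By (\ref{tangent}) we have
$d\phi=0$, so $q>1$. Let $\sigma\colon\overline V\to\overline V$ be the additive
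bijection which takes the $q$-th root of each coordinate. Then
$\rho(f)=[\sigma(\bar f)]$ is a morphism on a dense open subset of $W$, and
$d\rho\neq 0$ by the maximality of $q$. We identify the tangent space at
$\rho(f)$ with $E_f=\overline V/\bF\sigma(\bar f)$.

Fix $t\in M_1\setminus I_\ell(1)$. For $(f,Q)$ and $B$ as in
Claim~\ref{fibre}, the map $\rho$ sends $B$ into the projective span of
$\sigma(\bar f)$ and $\sigma(\overline{Qt})$. Consequently, for all
$l\in I_\ell(1)$,
\begin{equation}\label{prop}
d\rho_f(Ql)\ \text{ and }\ \sigma(\overline{Qt})\ \text{ are linearly dependent
in } E_f.
\end{equation}
This is a closed condition on $(f,Q)$, as the $q$-th powers of the relevant
minors are regular functions. So it holds for general $f$ and for all $Q$.

Fix a general $f$, an element $l\in I_\ell(1)$, and a general product $Q'$ of
$d-2$ linear forms. Define maps $\alpha,\beta\colon S_1\to E_f$ by
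$$\alpha(L)=d\rho_f(LQ'l),\qquad \beta(L)=\sigma(\overline{LQ't}).$$
The map $\alpha$ is linear, whereas
$\beta(L+aL')=\beta(L)+a^{1/q}\beta(L')$. The binary form $\overline{Q't}$ is
nonzero and does not divide $\bar f$. Hence $\beta(L)$ and $\beta(L')$ are
linearly independent, for general $L$ and $L'$. By (\ref{prop}) we can write
$\alpha(L)=b\beta(L)$ and $\alpha(L')=b'\beta(L')$. Applying (\ref{prop}) with
$Q=(L+aL')Q'$, we find
$$b\,a^{1/q}=b'a\qquad\text{for all } a\in\bF.$$
Since $q>1$, this forces $b=b'=0$. So $\alpha=0$. The products $LQ'l$ span
$I_\ell(d)$, and therefore $d\rho_f$ vanishes on $I_\ell(d)$. It also vanishes on
$\bF f$, because $\rho$ is invariant under scalars. By (\ref{tangent}) we get
$d\rho=0$, a contradiction.

\vspace{5pt}

The constant value of $\phi$ is an effective divisor of degree $d$ on $\ell$. It
is fixed by $P_\ell$, which is transitive on $\ell\setminus\{x\}$. So it equals
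$d\cdot x$. The assertion of the lemma thus holds on a dense subset of $W$, and
hence on a dense subset of $Y=\overline{P\cdot W}$. The lines through $x$ form a
projective variety, so the condition is closed and holds on all of $Y$.
\end{proof}

\begin{lemma}\label{special}
Let $n\geq 4$ and $d=2n-2$. Suppose there is a line $\ell$ through $y$ such that
$F|_\ell$ vanishes at $y$ to order at least $d$. Then
$$g\geq 1+2^{n-2}(n-3).$$
\end{lemma}

\begin{proof}
Let $\Phi$ be the variety of pairs $(y',\ell')$, where $y'$ is a point of a line
$\ell'\subset\bP^n$. It has dimension $2n-1$. Let $\sI\subset S_d\times\Phi$
consist of the triples $(F',y',\ell')$ with $\ord_{y'}(F'|_{\ell'})\geq d$. This
is a subbundle of corank $d$, so it is irreducible of dimension $\dim S_d+1$. By
(\ref{dimR}), the point $(F,y,\ell)$ is generic in $\sI$ over $\bF$. Hence
$(y,\ell)$ is a generic point, over $\bF\gen{F}$, of a curve $C'$ in the fibre
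$\sI_F\subset\Phi$. This curve projects onto $C$.

Let $D\subset\bP^n_{\bF}$ be a smooth complete intersection of $n-1$ quadrics. By
adjunction it has genus $1+2^{n-2}(n-3)$. Let $D'\subset\Phi$ be the curve formed
by the points of $D$ with their tangent lines, and pick $(y_0,\ell_0)\in D'$. As
$\ell_0\not\subset D$, we can choose the defining quadrics $q_1,\ldots,q_{n-1}$ so
that none of them vanishes on $\ell_0$. Put $F_0=q_1\cdots q_{n-1}$, so that
$D'\subset\sI_{F_0}$. For $(y',\ell')\in\sI_{F_0}$ near $(y_0,\ell_0)$, each
$q_i|_{\ell'}$ is nonzero, and so each must have a double zero at $y'$. Therefore
$\sI_{F_0}$ and $D'$ agree, as sets, near $(y_0,\ell_0)$.

Take a finitely generated extension of $\bF$ over which $F,y,\ell$ and $C'$ are
defined. It contains the function field of $\sI$. So it is the fraction field of
a discrete valuation ring $\sO$ which dominates the local ring of $\sI$ at
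$(F_0,y_0,\ell_0)$. The special fibre of the closure of $C'$ in $\Phi_{\sO}$ has
pure dimension one, contains $(y_0,\ell_0)$ and lies in $\sI_{F_0}$. It must
contain $D'$. Hence $D$ is a component of the special fibre of the closure of
$C$ in $\bP^n_{\sO}$.

After a finite extension of $\sO$, the normalization of $C$ has a nodal model
which maps onto this closure, by semistable reduction. Its special fibre has
arithmetic genus $g$, and one of its components dominates $D$. The genus of that
component is at most $g$, and is at least the genus of $D$.
\end{proof}

The last lemma rests on Castelnuovo's estimate for the Hilbert function. Uniform
position can fail in characteristic $p$ (see [Rt]), so we derive the estimate
from the following theorem of Hou, Leung and Xiang [HLX]. {\it If
$\kappa'/\kappa$ is a finite separable extension and $A,B\subset\kappa'$ are
nonzero $\kappa$-subspaces, then}
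$$\dim AB\geq\dim A+\dim B-\dim\{z\in\kappa'\mid zAB\subset AB\}.$$

\begin{lemma}\label{cast}
Suppose that $C$ lies in no plane and that $g\geq h_C(m)-n+2$. Then
$h_C(m)\geq (m+1)^2$.
\end{lemma}

\begin{proof}
Let $e=\deg C\geq 3$. Let $H$ be the generic hyperplane, defined over the
function field $\kappa$ of the dual of $\bP^n_k$. It meets $C$ transversally, and
$\Gamma=C\cap H$ is the spectrum of a separable field extension $\kappa'/\kappa$
of degree $e$. The triples formed by two distinct points of $C$ and a hyperplane
through them make up an irreducible variety. So the Galois group acts doubly
transitively on the geometric points of $\Gamma$, and there is no field strictly
between $\kappa$ and $\kappa'$.

Choose a coordinate $x_0$ which does not vanish identically on $C$, and let
$A\subset\kappa'$ be the $\kappa$-span of the $x_i/x_0$. Then
$h_\Gamma(j)=\dim A^j$. Since $C$ is reduced and connected, $\Gamma$ spans a
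hyperplane in the span of $C$, and so $\dim A\geq 3$. The stabilizer of $A^{j+1}$
is an intermediate field, so it equals $\kappa$ unless $A^{j+1}=\kappa'$. Hence
$\dim A^{j+1}\geq\min\{e,\,\dim A^j+2\}$, and
\begin{equation}\label{growth}
h_C(j)-h_C(j-1)\geq h_\Gamma(j)\geq\min\{e,\,2j+1\}.
\end{equation}
If $e\geq 2m+1$, the lemma follows on summing over $0\leq j\leq m$.

Suppose $e\leq 2m$, and put
$$\gamma=\sum_{j\geq 1}\max\{0,\,e-2j-1\}\leq (e-2)^2/4.$$
By (\ref{growth}), $h_C(j)\geq ej+1-\gamma$ for all $j\geq 0$. For large $j$ this
shows that the arithmetic genus of $C$ is at most $\gamma$. Taking $j=m$ and
using $m\geq n-3$, we get
$$\gamma\geq g\geq em+1-\gamma-(n-2)\geq (e-1)m-\gamma.$$
Thus $(e-2)^2\geq 2m(e-1)\geq e(e-1)$, which is false.
\end{proof}

\section{Main results}

\noindent{\it Proof of Theorem~\ref{main}}.\quad Statement (1) is
Proposition~\ref{plane}. Let $C$ be non-planar, and let $R\subset V$ be the
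variety attached to it in Section 3. If $c_m(R)=0$, then Lemmas~\ref{cover}
and~\ref{cast} give
$$g\geq (m+1)^2-n+2=(d-n)^2-n+2.$$

Suppose $c_m(R)>0$. By Lemma~\ref{drop} and (\ref{codimR}),
$$m+1\geq n-2\geq c_0(R)>c_1(R)>\cdots>c_m(R)\geq 1.$$
Hence $m+1=n-2$, and $c_j(R)=m+1-j$ for $0\leq j\leq m$. Thus $d=2n-2$, which
forces $n\geq 4$. Moreover $R$ has codimension $d-n\geq 2$, and $c_1(R)=d-n-1$.
So Lemma~\ref{contact} applies to $R$. As $\sR=G\cdot(R\times\{x\})$, the
hypothesis of Lemma~\ref{special} holds at $(F,y)$. We conclude that
$$g\geq 1+2^{n-2}(n-3)>(n-2)(n-3)=(d-n)^2-n+2.$$
This gives statement (2).

For $n=3$ both bounds in the theorem are at least $3$. For $n\geq 4$ both are at
least $(n-2)(n-3)\geq 2$. So $X$ has no curve of genus $0$ or $1$. $\Box$

\vspace{7pt}

\noindent{\it Proof of Proposition~\ref{hilb}}.\quad Here $m\geq n-2$, so
$c_0(R)\leq m$ by (\ref{codimR}). Lemma~\ref{drop} gives $c_m(R)=0$, and
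Lemma~\ref{cover} applies. $\Box$

\vspace{7pt}

\noindent{\it Proof of Corollary~\ref{surf}}.\quad Put
$g_0=\binom{d-1}{2}-3=d(d-3)/2-2$. By Theorem~\ref{main}, a plane section of $X$
has genus at least $g_0$, and every other curve has genus at least
$$(d-3)^2-1=g_0+\frac{(d-4)(d-5)}{2}.$$
To finish (1), it suffices to find a plane section with three singular points.
It will be reduced and irreducible by Proposition~\ref{plane}, and so its genus
will be at most $g_0$.

Consider tuples $(F',l,z_1,z_2,z_3)$, where $F'\in S_d$, where $l(s,t)$ is a
polynomial of degree at most one, and where the $z_i$ are distinct points of the
affine plane. Let $\sJ$ be the $\bF$-scheme of such tuples for which
$F'(1,s,t,l(s,t))$ and its two partial derivatives vanish at each $z_i$. Over
$S_d$ it is given by nine equations in nine unknowns. Take
$$F'=\Pi(x_0,x_1,x_2)+x_3x_0^{d-1},\qquad l=0,$$
where $\Pi$ is a product of $d$ general linear forms, and let $z_1,z_2,z_3$ be
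three non-collinear nodes of $\{\Pi=0\}$. A tangent vector
$(\dot l,\dot z_1,\dot z_2,\dot z_3)$ to the fibre of $\sJ\to S_d$ at this point
satisfies $\dot l(z_i)=0$ for each $i$, so $\dot l=0$. The Hessian matrix at a
node is invertible in every characteristic, so the $\dot z_i$ vanish as well.
Hence $\sJ\to S_d$ is \'etale at this point. Its image contains a dense open set
defined over $\bF$, and therefore contains $F$.

For (2), let $C\subset X$ have genus $g\leq\binom{d-1}{3}-2$.
Proposition~\ref{hilb} gives
$$h_C(d-4)\leq g+1<\binom{d-1}{3}=\dim S_{d-4}.$$
So $C$ lies on a surface of degree $d-4$, and $\deg C\leq d(d-4)$ by B\'ezout's
theorem. $\Box$

\end{document}
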